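\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,braket,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\tz}{\mathrm{tz}}

\title{Quasi-linear in-place quantum multiplication and inversion,\\ and Shor's algorithm on $n+O(1)$ qubits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Halpenny, Sireesh and Wallden recently gave in-place quantum circuits for multiplication and inversion modulo $2^n$ with $O(n^{1+\epsilon})$ gates and no ancilla qubits. We make these operations quasi-linear, and we extend multiplication by a constant to every modulus. Write $\M(n)=n\log n\,2^{O(\log^* n)}$. Multiplication by a classical integer, standard or modulo $2^n$, takes $O(\M(n))$ gates and depth $O(\log^3 n)$. Multiplication by a quantum integer and inversion modulo $2^n$ take $O(\M(n)\log n)$ gates and depth $O(n)$. None of these circuits uses an ancilla, even for an arbitrary non-zero quantum multiplier. They consist of NOT, CNOT and Toffoli gates, except in one case where parity forbids this. For any $n$-bit modulus $N$, we then multiply in place by a classical unit, exactly, with $O(\M(n)\log^2 n)$ gates and a constant number of ancillas. The best previous ancilla count we know for this operation is $n/2+O(1)$. As a consequence, Shor's algorithm runs on $n+O(1)$ qubits with $\widetilde O(n^2)$ gates.
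\end{abstract}

\section{Intro \& Main Results}

Let $a$ be a unit modulo $N\le 2^n$. The map $z\mapsto az \bmod N$ is a permutation, so in principle it can be applied to an $n$-qubit register with almost no other memory. The textbook circuit instead uses a second register:
\begin{equation}
\ket{z}\ket{0}\longmapsto\ket{z}\ket{az\bmod N}\longmapsto\ket{0}\ket{az \bmod N}.
\end{equation}
Fast multiplication algorithms usually need further workspace on top of this. In particular, the known quasi-linear quantum multipliers, such as \cite{NZLS}, use at least linearly many ancillas.

Kahanamoku-Meyer and Yao \cite{KMY} removed the workspace from out-of-place multiplication, at a cost of $O(n^{1+\epsilon})$ gates. Halpenny, Sireesh and Wallden \cite{HSW} also removed the second register when $N=2^n$, at the same cost. Both works run Toom--Cook multiplication in the phase, so they need rotations by arbitrary angles, and their constants grow as $\epsilon\to0$. The authors of \cite{HSW} ask for better depth with a quantum multiplier, and for an extension to other moduli.

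For general $N$, the smallest circuit we know is Zalka's \cite{Zal}. It writes $a$ as a ratio of two half-length integers, and uses $n/2+O(1)$ ancillas and $\Theta(n)$ additions. Zalka asked whether a single $n$-qubit register could suffice. The subquadratic modular multiplier of \cite{KMY} is approximate and needs more than $n$ ancillas.

\textbf{Our Contributions.} We improve the gate count and depth of all five operations in the main table of \cite{HSW}, and we remove the ancillas from the one operation that needed them (Table \ref{tab}). Throughout,
\begin{equation}
\M(n)=n\log n\cdot \kappa^{\log^* n},
\end{equation}
where $\kappa\ge1$ is the absolute constant produced in Appendix \ref{app:mac}. Our circuits are classical reversible circuits, so they compile exactly to Clifford+$T$ at the same asymptotic cost. The one exception is multiplication modulo $2^n$ by a constant $a\equiv3\pmod 4$. It is an odd permutation, and we use either one borrowed qubit or $O(n)$ one-qubit gates for it.

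We then multiply by a constant modulo an arbitrary $N$ with $O(1)$ ancillas and quasi-linearly many gates (Theorem \ref{thm:modN}). Shor's order-finding circuit therefore fits on $n+O(1)$ qubits with $\widetilde O(n^2)$ gates (Corollary \ref{cor:shor}). Earlier implementations of that circuit use $1.5n+O(1)$ qubits with at least cubically many gates \cite{Zal}, or $2n+O(\log n)$ qubits with $O(n^{2+\epsilon})$ gates \cite{KMY}. Other factoring algorithms make different trade-offs. For RSA moduli, \cite{CFS} reaches $n/2+o(n)$ qubits, which is fewer than ours, with $O(n^3)$ gates per run. Regev's algorithm \cite{Reg} has fewer gates per run, but it needs about $\sqrt n$ runs, and a recent low-space version uses about $4n$ qubits \cite{VKG}.

\begin{table}[t]
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l||c|c|c||c|c|c|c}
\hline
& \multicolumn{3}{c||}{\textbf{Previous}} & \multicolumn{4}{c}{\textbf{This work}}\\
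\textbf{In-place operation} & Gates & Ancillas & Depth & Gates & Ancillas & Depth & Thm\\
\hline
$z\mapsto az\bmod 2^n$, $a$ odd & $n^{1+\epsilon}$ & 0 & $n\log n$ & $\M(n)$ & 0 & $\log^3 n$ & \ref{thm:cmod}\\
$z\mapsto az$, $a\ne0$ & $n^{1+\epsilon}$ & 0 & $n\log n$ & $\M(n)$ & 0 & $\log^3 n$ & \ref{thm:cfull}\\
$z\mapsto xz\bmod 2^n$, $x$ odd & $n^{1+\epsilon}$ & 0 & $n^{1+\epsilon}$ & $\M(n)\log n$ & 0 & $n$ & \ref{thm:qmod}\\
$z\mapsto xz$, $x\ne0$ & $n^{1+\epsilon}$ & $\lceil\log m\rceil$ & $n^{1+\epsilon}$ & $\M(n)\log n$ & 0 & $n$ & \ref{thm:qfull}\\
$x\mapsto x^{-1}\bmod 2^n$ & $n^{1+\epsilon}$ & 0 & $n^{1+\epsilon}$ & $\M(n)\log n$ & 0 & $n$ & \ref{thm:inv}\\
\hline
$z\mapsto az\bmod N$ & $\Omega(n^2)$ & $n/2+O(1)$ & -- & $\M(n)\log^2 n$ & $O(1)$ & $n\log n$ & \ref{thm:modN}\\
\hline
\end{tabular}
\caption{\textbf{Main results.} The multiplier $a$ is classical and $x$ is quantum, each of $m=O(n)$ bits. Gate counts and depths are up to constant factors. The previous bounds are from \cite{HSW} in the first five rows and from \cite{Zal} in the last.}
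\label{tab}
\end{table}

Everything rests on a quasi-linear circuit for $z\mapsto z+xy$ that borrows a single qubit (Lemma \ref{lem:mac}). Computing on borrowed memory goes back to \cite{BC,BCKLS}. The closest results are the in-place polynomial products of Dumas and Grenet \cite{DG}, which have no carries to handle, and the catalytic Fourier transform and integer multiplication of Morrison Orozco, Sheffield and Williams \cite{MSW}, which use $O(\log n)$ clean bits and a large separate borrowed memory. Our underlying transform is of F\"urer type \cite{Fur,DKSS} and follows Harvey, van der Hoeven and Lecerf \cite{HHL}. The new ingredients are a way to prevent overflow in borrowed memory (Lemma \ref{lem:head}), the halving recursion in Theorem \ref{thm:main}, and an in-place reduction from the modulus $N$ to moduli at most $\sqrt N$ (Section \ref{sec:modN}).

\subsection{Paper Outline}
Section \ref{sec:main} proves one theorem that covers classical and quantum multipliers. Sections \ref{sec:classical}, \ref{sec:quantum} and \ref{sec:inv} derive the ancilla-free circuits from it. Section \ref{sec:modN} treats arbitrary moduli, and Section \ref{sec:disc} lists what remains open. The two longer subroutine proofs are in Appendices \ref{app:mac} and \ref{app:div}.

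\subsection{Conventions}
Logarithms are base 2, and $\log^*$ is the iterated logarithm. Connectivity is all-to-all. Unless we say otherwise, circuits consist of NOT, CNOT and Toffoli (NCT) gates, so it is enough to check them on basis states. All our circuits can be written down in classical polynomial time.

A \emph{clean} ancilla starts and ends in $\ket0$. A \emph{dirty}, or \emph{borrowed}, qubit starts in any state and must be restored. ``No ancillas'' excludes both kinds. Arithmetic on an $\ell$-qubit register is modulo $2^\ell$. We write $(T,G)$ for the concatenation of two registers, with $G$ least significant. The bit $[P]$ is 1 when $P$ holds, and $\tz(x)$ counts the trailing zeroes of $x$.

A \emph{word} is an integer each of whose binary digits is either a classical bit or the value of its own qubit. Registers and classical constants are both words. A word is \emph{odd} if its lowest digit is the classical bit 1. A circuit \emph{accumulates} $f$ into a register if it adds $f$ to that register and leaves all other qubits unchanged. Here $f$ must not depend on the target.

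We assume that $n$ exceeds an absolute constant. Every even permutation has an ancilla-free NCT circuit \cite{SPMH}, so any subproblem of bounded size costs $O(1)$ gates and one dirty qubit. We use the following operations on $n$ qubits, each of which takes $O(n)$ NCT gates and depth $O(\log n)$:
\begin{itemize}
\item adding one $n$-qubit register to another, with no ancillas \cite{NTSZ};
\item adding a classical constant, with one dirty qubit \cite[Theorem 1]{LL};
\item fan-out with no ancillas, and multi-controlled NOT, comparison with a constant and controlled increment with one dirty qubit (\cite{Van}; see \cite[Lemmas 2--5]{LL}).
\end{itemize}

\section{Main Theorem}\label{sec:main}

\subsection{Subroutines}
We start with three known circuit identities. Sequences of circuits are applied from left to right.

\emph{Linear rule} \cite{BC,BCKLS}. Let $U$ accumulate $f$ into borrowed registers $g$. Let $V$ accumulate $\Phi(g)$, where $\Phi$ is additive and may depend on other qubits. Then $V^{-1},U,V,U^{-1}$ accumulates $\Phi(g+f)-\Phi(g)=\Phi(f)$.

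\emph{Sign rule} \cite{Gid}. Let $V$ accumulate $f$ into $(T,e)$, where $e$ is a borrowed qubit. Let $C$ complement $(T,e)$ when another qubit $b$ is 1. Complementing turns subtraction into addition, so $V,C,V^{-1},C$ adds $2bf$ to $(T,e)$. That is, it accumulates $bf$ into $T$.

\emph{Shear rule} \cite{Zal}. Let $\Phi$ be additive and invertible. Add $\Phi u$ to $g$, subtract $\Phi^{-1}g$ from $u$, add $\Phi u$ to $g$, and swap the two registers. This maps $(u,g)\mapsto(\Phi u,-\Phi^{-1}g)$.

\begin{lemma}[Propagating a carry]\label{lem:carry}
Let $(T,G)$ be an $n$-qubit register in which $G$ has $h\ge2$ qubits. Let $f$ be a function of qubits outside this register, with $0\le f\le 2^{h-1}$. Suppose that $U$ accumulates $f$ into $G$, possibly borrowing from $T$. Then $f$ can be accumulated into $(T,G)$ with five calls to $U^{\pm1}$ and $O(n)$ further gates in depth $O(\log n)$. This uses one dirty qubit $e$, which $U$ may also borrow.
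\end{lemma}
\begin{proof}
Let $b$ and $b'$ be the top bit of $G$ before and after $U$. Since $f\le2^{h-1}$, the carry out of $G$ is $b(1-b')$. To accumulate $1-b'$ into $(T,e)$, apply $U$, increment $(T,e)$ if the top qubit of $G$ is 0, and apply $U^{-1}$. The increment borrows another qubit of $G$. The sign rule now accumulates $b(1-b')$ into $T$. Finish by applying $U$.
\end{proof}

\begin{lemma}[Adding a word]\label{lem:word}
A word can be accumulated into an $n$-qubit register $T$ with $O(n)$ gates, depth $O(\log n)$ and $O(n)$ dirty qubits.
\end{lemma}
\begin{proof}
Write the word modulo $2^n$ as $x+c$, where $x$ collects the quantum digits and $c$ the classical ones. Complete the qubits of $x$ to an $(n+1)$-qubit register by placing dirty qubits in the missing positions, and let $\mu$ have ones in exactly those positions. Add this register to $(T,e)$ twice, with the dirty qubits complemented the second time. The total added is $2x+\mu$. Then add the constant $2c-\mu$.
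\end{proof}

\begin{lemma}[Quasi-linear multiply-accumulate]\label{lem:mac}
Let $x$ and $y$ be words on qubits outside an $n$-qubit register. They may share qubits with each other. Then $xy$ can be accumulated into the register with $O(\M(n))$ gates, depth $O(\log^2n)$ and one dirty qubit.
\end{lemma}
\begin{proof}[Proof sketch]
The full proof is in Appendix \ref{app:mac}. We cut $x$ and $y$ into digits and convolve them by a Fourier transform over an extension of $\Z_{2^W}$. The convolution is bilinear, so it can run on borrowed memory. However, its coefficients arrive modulo $2^W$ on top of unknown values, and any overflow would corrupt the integer product. We therefore first permute the borrowed memory so that no slot can overflow. Finally, we split the product into $O(1)$ pieces, each small enough to borrow its memory from the target.
\end{proof}

\subsection{Main Theorem}

\begin{theorem}[Main Theorem]\label{thm:main}
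Let $x$ be an odd word on qubits outside an $n$-qubit register. The operation
\begin{equation}
\ket{z}_n\longmapsto\ket{xz\bmod 2^n}_n
\end{equation}
has a circuit with $O(\M(n)\log n)$ gates, depth $O(n)$ and one dirty qubit. If $x$ is classical, then $O(\M(n))$ gates and depth $O(\log^3n)$ suffice.
\end{theorem}
\begin{proof}
We first allow $n+1$ dirty qubits, and afterwards remove all but one.

\emph{Recursion.} If $n$ is odd, write $z=2z'+z_0$. Then
\begin{equation}\label{eq:peel}
xz=2\bigl(xz'+z_0(x-1)/2\bigr)+z_0,
\end{equation}
so one use of Lemma \ref{lem:mac} reduces the problem to $n-1$ qubits. If $n=2h$, write $z=2^hz_1+z_0$, borrow an $h$-qubit register $g$, and apply the following steps.
\begin{enumerate}
\item Multiply $z_1$ by $x$ modulo $2^h$.
\item Add $xz_0$ to $(z_1,g)$.
\item Multiply $z_0$ by $x$ modulo $2^h$.
\item Subtract the new value of $z_0$ from $(z_1,g)$.
\end{enumerate}
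Steps 2 and 4 together add $2^h\lfloor xz_0/2^h\rfloor$ to $(z_1,g)$. So $g$ is restored and $(z_1,z_0)$ holds $xz$. The costs obey $G(n)=2G(n/2)+O(\M(n))$ and $D(n)=2D(n/2)+O(\log^2n)$, which give the general bounds.

\emph{Classical multipliers.} If $x=a$ is classical, so is $a^{-1}\bmod 2^h$. Borrow a second $h$-qubit register $g'$, and perform Steps 1 and 3 by the shear rule with helper $g'$. Each step then costs three uses of Lemma \ref{lem:mac} and multiplies $g'$ by $-a^{-1}$. A single recursive multiplication by $a^2$ restores $g'$. Now $G(n)=G(n/2)+O(\M(n))=O(\M(n))$ and $D(n)=D(n/2)+O(\log^2n)=O(\log^3n)$.

\emph{Removing the borrowed registers.} Cut $z$ into $O(1)$ blocks of at most $n/5$ qubits, and process them from the most significant down. Let $u$ be the current block, with $k$ qubits. The register $T$ above it has already been multiplied by $x$. Write $x=2^kx_1+x_0$ with $x_0<2^k$. It remains to add $x_1u+f$ to $T$, where $f=\lfloor x_0u/2^k\rfloor<2^k$, and then to multiply $u$ by $x_0$.

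Lemma \ref{lem:mac} adds $x_1u$. Let $G$ be the lowest $k+1$ qubits of $T$, or all of $T$ if it is shorter. Apply Steps 2--4 with $(G,u,x_0)$ in place of $(z_1,z_0,x)$, and then undo Step 3. This accumulates $f$ into $G$. It occupies at most $4k+2\le n$ qubits, counting those borrowed by the recursion, so it fits inside the $z$-register. Lemma \ref{lem:carry} extends the addition to all of $T$. Finally, multiply $u$ by $x_0$, borrowing from the other blocks. In total we make $O(1)$ calls to the recursion.
\end{proof}

Running this circuit backwards \emph{divides} by $x$ modulo $2^n$.

\section{Multiplication with a classical integer}\label{sec:classical}

\begin{theorem}[Classical multiplier mod $2^n$]\label{thm:cmod}
For odd $a$, the operation $\ket z_n\mapsto\ket{az\bmod2^n}_n$ has a circuit with $O(\M(n))$ gates, depth $O(\log^3n)$ and no ancillas. If $a\equiv1\pmod4$, the circuit is NCT. If $a\equiv3\pmod 4$, it also contains $O(n)$ one-qubit gates, and no ancilla-free NCT circuit exists.
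\end{theorem}
\begin{proof}
Let $a\equiv1\pmod4$ and use Equation \eqref{eq:peel}. Multiply the top $n-1$ qubits by $a$, borrowing the lowest qubit $z_0$. Then add $z_0(a-1)/4$ to the top $n-2$ qubits, borrowing the second lowest.

For $a\equiv3\pmod4$, multiply by $-a$ and then negate. Negation is a complement followed by an increment, and we make the increment ancilla-free as in \cite{Gid}. Write the register as $(b,v)$ with $b$ a single qubit, and let $P$ apply the phase $e^{i\pi bv/2^{n-1}}$. Apply $P^{-1}$, increment $v$ while borrowing $b$, and apply $P$. The resulting phase is $e^{i\pi b/2^{n-1}}(-1)^{b[v=2^{n-1}-1]}$, where $v$ is the initial value. Cancel the first factor by a rotation on $b$, and conjugate the whole sequence by a Hadamard on $b$. This flips $b$ exactly when $v$ overflows. Since $2bv_j=b+v_j-(b\oplus v_j)$, the gate $P$ needs only two fan-outs and $O(n)$ rotations in constant depth.

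On four or more qubits, NCT circuits give even permutations. So multiplication by $-a$ is even, by the first case. Negation consists of $2^{n-1}-1$ transpositions, so multiplication by $a$ is odd.
\end{proof}

\begin{theorem}[Classical multiplier]\label{thm:cfull}
Let $m=O(n)$ and $0<a<2^m$. The operation $\ket0_m\ket z_n\mapsto\ket{az}_{m+n}$ has an NCT circuit with $O(\M(n))$ gates, depth $O(\log^3n)$ and no ancillas.
\end{theorem}
\begin{proof}
Write $a=2^ja'$ with $a'$ odd. We multiply all $m+n$ qubits by $a'$ and then shift them cyclically by $j$ places. If $a'\equiv1\pmod4$, Theorem \ref{thm:cmod} applies directly. Otherwise $m\ge2$, and we negate before multiplying by $-a'$. To negate, decrement the low $n+1$ qubits while borrowing the top qubit, copy the resulting sign bit into the $m-1$ zero qubits, and complement everything.
\end{proof}

\section{Multiplication with a quantum integer}\label{sec:quantum}

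\subsection{Subroutines}
The ancillas in \cite{HSW} store $\tz(x)$. We shift by this amount without storing it.

\begin{lemma}[Shifting by a trailing zero count]\label{lem:shift}
Let $V$ be a register of $m=O(n)$ qubits that holds a non-zero value, and suppose that the number of other qubits is between $n$ and $O(n)$. Any register outside $V$ can be shifted cyclically by $\tz(V)$ places with $O(n\log n)$ gates, depth $O(\log^2n)$ and no ancillas.
\end{lemma}
\begin{proof}
Let $V$ hold $v$ and put $t=\tz(v)$. The strings $v$ and $v-1$ differ exactly in positions $0,\dots,t$. Let $\pi_j$ be the parity of the positions that are positive multiples of $2^j$. Then bit $j$ of $t$ is $t_j=\pi_j(v)\oplus\pi_j(v-1)$. Two parities, a decrement and an increment therefore XOR $t_j$ into any qubit outside $V$, and the last two can borrow that qubit. Conjugating by a fan-out XORs $t_j$ into many qubits at once.

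A cyclic shift by $2^j$ is a product of two layers of disjoint swaps. Split each layer into $O(1)$ groups of at most $n/3$ swaps. For one group at a time, give each swap its own borrowed flag outside $V$. Apply the swaps controlled on their flags, XOR $t_j$ into all the flags, and repeat both steps. The flags are restored, and each swap acts exactly when $t_j=1$. Each of the $O(\log n)$ values of $j$ costs $O(n)$ gates and depth $O(\log n)$.
\end{proof}

\subsection{Main Results}

\begin{theorem}[Quantum multiplier mod $2^n$]\label{thm:qmod}
For odd $x$, the operation $\ket x_m\ket z_n\mapsto\ket x_m\ket{xz\bmod2^n}_n$ has an NCT circuit with $O(\M(n)\log n)$ gates, depth $O(n)$ and no ancillas.
\end{theorem}
\begin{proof}
Regard the lowest digit of $x$ as the classical bit 1. The qubit that stores it is then idle, and Theorem \ref{thm:main} can borrow it.
\end{proof}

\begin{remark}
The unified operation of \cite[Theorem 2.5]{HSW} maps $(x,y)$ to $2^mbw^\alpha x+cw^\beta y$, with $b,c,w$ odd and $\alpha,\beta\in\{0,1\}$. It amounts to multiplying $x$ by $bc^{-1}w^{\alpha-\beta}$ and then $(x,y)$ by $cw^\beta$. So it inherits the bounds of Theorems \ref{thm:cmod} and \ref{thm:qmod}.
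\end{remark}

\begin{theorem}[Quantum multiplier]\label{thm:qfull}
Let $m=O(n)$. For all $0<x<2^m$, the operation $\ket x_m\ket0_m\ket z_n\mapsto\ket x_m\ket{xz}_{m+n}$ has an NCT circuit with $O(\M(n)\log n)$ gates, depth $O(n)$ and no ancillas.
\end{theorem}
\begin{proof}
The case $m=1$ is trivial. Write $x=2^tx'$ with $x'$ odd. Call the registers $X=(U,x_0)$, $Y$ and $Z$, where $x_0$ is the lowest qubit of $X$. Note that $x_0=0$ exactly when $t>0$. The idea is to record $t$ by a marker in the top $t$ qubits of $Y$, which the product $x'z$ never reaches. Let $V$ be the register formed by $x_0,Y_{m-1},\dots,Y_1$, with $x_0$ least significant.
\begin{enumerate}
\item Flip the lowest qubit of $Y$ if $x_0=0$, and shift $Y$ right by $\tz(X)$. Now $Y=2^{m-t}\bmod2^m$, so $\tz(V)=t$.
\item Shift $U$ right by $\tz(V)$, and flip its top qubit if $x_0=0$. Now the odd word $2U+1$ equals $x'$.
\item Divide $Y$ by this word, and then multiply $(Y,Z)$ by it. Both uses of Theorem \ref{thm:main} borrow $x_0$. Now
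\begin{equation}
(Y,Z)=(2^{m+n-t}+x'z)\bmod 2^{m+n}.
\end{equation}
Since $x'z<2^{m+n-t}$, we again have $\tz(V)=t$.
\item Undo Step 2, which restores $X=x$.
\item Shift $(Y,Z)$ left by $\tz(X)$. For $t>0$ this brings the marker to the lowest qubit, so flip that qubit if $x_0=0$.
\end{enumerate}
The result is $2^tx'z=xz$. All shifts are cyclic and use Lemma \ref{lem:shift}.
\end{proof}

\section{Multiplicative inverse}\label{sec:inv}

The ancilla-free inversion in \cite{HSW} performs $\Theta(\log n)$ Newton steps, each on nearly the whole register. We use their step only $O(1)$ times, after a cheaper start.

\begin{theorem}[Inversion mod $2^n$]\label{thm:inv}
For odd $x$, the operation $\ket x_n\mapsto\ket{x^{-1}\bmod2^n}_n$ has an NCT circuit with $O(\M(n)\log n)$ gates, depth $O(n)$ and no ancillas.
\end{theorem}
\begin{proof}
The lowest digit stays 1 throughout. We treat it as classical and use its qubit as the dirty qubit of Section \ref{sec:main}.

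\emph{With $n$ dirty qubits.} Let $h=\lceil n/2\rceil$ and $x=2^hx_1+x_0$, so that $x^{-1}\equiv x_0^{-1}-2^hx_1x_0^{-2}\pmod{2^n}$. Borrow an $h$-qubit register $g$. Multiply $x_1$ by $-x_0^{-2}$, using three calls to Theorem \ref{thm:main}. Add $x_0^{-1}\bmod 2^n$ to $(x_1,g)$, by multiplying $(x_1,g)$ by $x_0$, incrementing it, and dividing it by $x_0$. Invert $x_0$ recursively modulo $2^h$, and subtract the result from $(x_1,g)$. This restores $g$ and leaves $x^{-1}$ in $(x_1,x_0)$. There is one recursive call, so the total cost is $O(\M(n)\log n)$ gates and depth $O(n)$.

\emph{Starting without ancillas.} Now let $h=\lfloor n/8\rfloor$ and $x=2^hx_1+x_0$. Put $y=x_0^{-1}\bmod2^h$ and $x_0y=1+2^hc$, so that $0\le c<2^h$. Replace $x_0$ by $y$, borrowing from $x_1$, and multiply $x_1$ by $y$. Next we add $c$ to this upper register. Let $G$ be its lowest $h+1$ qubits, and let $g$ be $h$ borrowed qubits. Adding $x_0y-1$ to $(G,g)$ accumulates $c$ into $G$. We can accumulate $x_0$ into a borrowed $(2h+1)$-qubit register by inverting $y$, adding, and inverting back. The linear rule and Lemma \ref{lem:mac} then accumulate $x_0y$. All this occupies at most $6h+2\le n$ qubits, and Lemma \ref{lem:carry} propagates the carry. The register now holds $(z,y)$, where
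\begin{equation}\label{eq:newton}
xy\equiv1+2^hz\pmod{2^n}.
\end{equation}

\emph{Doubling.} This step is \cite[Lemma 5.3]{HSW}. Multiply $z$ by $-y$. If $2h\ge n$, the register now holds $y(1-2^hz)\equiv x^{-1}$, and we are done. Otherwise write the new upper part as $2^hv+u$ with $u<2^h$, and put $y'=2^hu+y$. Since $xy^2\equiv y-2^hu-2^{2h}v$, we have
\begin{equation}
y^2(xy'-1)\equiv-2^{2h}(y'v+u^2)\pmod{2^n}.
\end{equation}
Multiply $v$ by $y'$, add $u^2$, divide twice by $y$, and negate. This gives Equation \eqref{eq:newton} with $2h$ in place of $h$. At most four such steps finish the inversion.
\end{proof}

\section{Arbitrary moduli}\label{sec:modN}

Zalka \cite{Zal} multiplies by a short factor $r$ by computing and then erasing the quotient $\lfloor rz/N\rfloor$, which costs $\log r$ ancillas. We obtain the quotient in place, as a digit of $z$. One multiplication modulo $r$ then turns it into a digit of the output. This gives a recursion on the modulus.

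In this section $O(1)$ clean ancillas are available, and all integers have $O(n)$ bits. A variable with $B$ possible values occupies $\log B+O(1)$ qubits, in two's complement if it is signed. Qubits known to be zero return to the pool of ancillas.

\subsection{Subroutines}

\begin{lemma}[In-place division]\label{lem:div}
For classical $1\le r\le B$, the map $w\mapsto(\lfloor w/r\rfloor,\,w\bmod r)$ on $0\le w<B$ has a circuit on $\log B+O(1)$ qubits with $O(\M(n)\log n)$ gates and depth $O(n)$.
\end{lemma}
\begin{proof}[Proof sketch]
We use recursive division \cite{BZ} with a truncated divisor, and erase each correction flag as soon as it has been used. The full proof is in Appendix \ref{app:div}.
\end{proof}

\begin{lemma}[Modular accumulation]\label{lem:modacc}
Let $b\ge0$ and $Q\ge1$ be classical, and let $c$ be a $k$-qubit register. Each of the following takes $O(\M(n))$ gates and depth $O(\log^3n)$.
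\begin{enumerate}
\item[(a)] Accumulating $\Delta(c)$, or $R(c)=bc-Q\Delta(c)$, for a certain integer function $\Delta$ such that $0\le R(c)<3Q$.
\item[(b)] Adding $\pm bc$ modulo $Q$ to a variable $t\in[0,Q)$. More generally, adding modulo $Q$ any function $V(c)$ with $|V|=O(Q)$ that can be accumulated at this cost.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $\alpha$ be the largest odd integer not exceeding $2^kb/Q$, and put $\Delta(c)=\lfloor\alpha c/2^k\rfloor$. Then $bc/Q-3<\Delta(c)\le bc/Q$, which gives the bounds on $R$. To add $\Delta(c)$ to $T$, divide $T$ by $\alpha$, multiply $(T,c)$ by $\alpha$, and divide $c$ by $\alpha$, using Theorem \ref{thm:main} each time. To subtract $Q\Delta(c)$, where $Q=2^jQ'$ with $Q'$ odd, ignore the lowest $j$ qubits of $T$. Divide the rest by $Q'$, subtract $\Delta(c)$, and multiply by $Q'$. Lemma \ref{lem:mac} adds $bc$.

(b) Add $V$ over the integers. The value $f=\lfloor(t+V)/Q\rfloor$ is bounded, so $O(1)$ comparisons compute it into $O(1)$ ancillas. Subtract $fQ$ and $V$. The register now holds $t-fQ$, from which $f$ can be erased by comparisons. Adding $V$ again leaves $(t+V)\bmod Q$. For $\pm bc$, take $V=\pm R$.
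\end{proof}

\begin{lemma}[Merging two digits]\label{lem:merge}
Let $r\ge2$, $r^2\le N$ and $d=\lceil N/r\rceil$. Let $0<e<r$ be a classical integer coprime to $r$. Consider variables $0\le c<r$ and $|t|\le d$.
\begin{enumerate}
\item[(a)] The bit $[rt+ec\ge N]$ can be XORed into an ancilla.
\item[(b)] On the pairs with $0\le rt+ec<N$, the map $(c,t)\mapsto w=rt+ec$ can be performed with one in-place multiplication modulo $r$. During that multiplication, the only other variable lies in $[0,Q)$ for a classical $Q$ with $rQ\le N(1+O(N^{-1/3}))$.
\end{enumerate}
Apart from this multiplication, both parts take $O(\M(n)\log n)$ gates and depth $O(n)$.
\end{lemma}
\begin{proof}
Take $\Delta$ and $R$ from Lemma \ref{lem:modacc}(a), with $e$ in place of $b$ and $r$ in place of $Q$. Add $\Delta(c)$ to $t$, giving $\tau$ with
\begin{equation}\label{eq:tau}
rt+ec=r\tau+R(c),\qquad 0\le R(c)<3r .
\end{equation}
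Since $r\le d$, this register only has to hold values of size $O(d)$ in what follows.

(a) The bit is 1 if $\tau\ge d$, and 0 if $\tau\le d-4$. Treat the three remaining values $\tau_0$ in turn. Set a flag to $[\tau=\tau_0]$ and add $R(c)$ to the register. Flip the output if the flag is set and the register is at least $\tau_0+N-r\tau_0$. Undo the addition and the flag. At the end, subtract $\Delta(c)$.

(b) Let $Q$ be the least integer at least $d+2$ that is coprime to $r$. Iwaniec \cite{Iwa} proved that, for an absolute constant $C$, every interval of length $C\log^2r$ contains an integer coprime to $r$. Hence $rQ\le N+O(r\log^2r)$, which gives the stated bound. Let $\bar r=r^{-1}\bmod Q$.

Equation \eqref{eq:tau} gives $-2\le\tau<d$, so $\tau+2\in[0,Q)$. Starting from $\tau+2$ and working modulo $Q$, subtract $\Delta(c)+2$ and add $\bar r ec$. The register now holds $\bar rw\bmod Q$. Next multiply $c$ by $e$ modulo $r$, which turns it into $\rho=w\bmod r$. Subtract $\bar r\rho$ modulo $Q$. This leaves $(w-\rho)/r=\lfloor w/r\rfloor$, because that integer lies in $[0,Q)$. The inverse of Lemma \ref{lem:div} assembles $w$.
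\end{proof}

\subsection{Main Results}

\begin{theorem}[Classical multiplier mod $N$]\label{thm:modN}
Let $2\le N\le2^n$ and $\gcd(a,N)=1$. The operation
\begin{equation}
\ket z_n\longmapsto\ket{az\bmod N}_n,\qquad 0\le z<N,
\end{equation}
has an NCT circuit with $O(\M(n)\log^2n)$ gates, depth $O(n\log n)$ and $O(1)$ clean ancillas. The constants do not depend on $a$ or $N$, and the construction does not need the factorisation of $N$.
\end{theorem}
\begin{proof}
We give two reductions, combine them into a recursion, and then bound the space.

\emph{Reduction A: a short multiplier.} Let $r\ge2$ be coprime to $N$, with $r^2\le N$. We multiply by $r$ modulo $N$ using one multiplication modulo $r$. Put $d=\lceil N/r\rceil$ and $e=rd-N$, so that $0<e<r$ and $\gcd(e,r)=1$. Use Lemma \ref{lem:div} to write $z=cd+t$, with $0\le c<r$ and $0\le t<d$. As in Schrage's method \cite{Sch},
\begin{equation}
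rz-cN=rt+ec\in[0,2N).
\end{equation}
Compute the flag $[rt+ec\ge N]$ by Lemma \ref{lem:merge}(a). If it is set, replace $(c,t)$ by $(c+1,t-d)$, which lowers $rt+ec$ by $N$. The flag now equals $[t<0]$, so we can erase it. At this point $c=\lfloor rz/N\rfloor<r$ and $rt+ec=rz\bmod N$. Lemma \ref{lem:merge}(b) finishes.

\emph{Reduction B: a known divisor.} Let $N=\gamma d$ with $2\le\gamma\le d$. We multiply by $a$ modulo $N$ using one multiplication by $a$ modulo $d$ and one multiplication modulo $\gamma$. Write $a=\gamma a_1+e$ with $0<e<\gamma$. Use Lemma \ref{lem:div} to write $z=\gamma t+c$ with $0\le c<\gamma$. Multiply $t$ by $a$ modulo $d$, and add $a_1c$ to it modulo $d$. With this new $t$,
\begin{equation}
az\equiv\gamma t+ec\pmod N,\qquad 0\le\gamma t+ec<2N.
\end{equation}
Compute the flag $[\gamma t+ec\ge N]$, subtract $d$ from $t$ if it is set, and erase it using $[t<0]$. Lemma \ref{lem:merge}(b) with $r=\gamma$ finishes.

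\emph{The recursion.} As in \cite{Zal}, stop the extended Euclidean algorithm on $(N,a)$ at the first remainder that is at most $\sqrt N$. This gives $1\le u,v\le\sqrt N$ with $au\equiv\pm v\pmod N$. Since $a$ is a unit, $\gcd(u,N)=\gcd(v,N)$. Call this number $\gamma$, and put $N'=N/\gamma$, $u'=u/\gamma$ and $v'=v/\gamma$. Then $u'$ and $v'$ are coprime to $N'$, both are at most $\sqrt{N'}$, and $a\equiv\pm v'/u'\pmod{N'}$.

To multiply by $a$ modulo $N'$, apply Reduction A for $v'$ and the inverse of Reduction A for $u'$, omitting any factor equal to 1. If the sign is negative, also replace each non-zero value $t$ by $N'-t$, which takes $O(n)$ gates and a temporary flag. If $\gamma>1$, Reduction B lifts this to a multiplication modulo $N$.

So there are at most three recursive calls, with moduli $\gamma$, $u'$ and $v'$. Each is at most $\sqrt N$, and their product $uv/\gamma$ is at most $N$. The recursion therefore has $O(\log n)$ levels, and the bit lengths of the moduli in one level sum to $O(n)$. Each level costs $O(\M(n)\log n)$ gates and depth $O(n)$.

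\emph{Space.} During a recursive call, the caller keeps one or two variables. Rounding their ranges up to powers of two could waste a qubit per level, and $\Theta(\log n)$ qubits in all. We avoid this by passing the unused fraction of a qubit down the recursion, in the spirit of \cite{DPT}.

A call with modulus $N$ receives $\Lambda$ qubits. They hold the argument $z<N$, a \emph{spill} $s<S$ that must be returned unchanged, and zeroes elsewhere. The bound $S\le2N$ is classical. Define the \emph{slack} of the call as $\sigma=\Lambda-\log(NS)$. The first call has $S=1$.

Outside its recursive calls, a call holds $O(1)$ variables whose ranges have product $O(NS)$, and it uses $O(1)$ scratch qubits. So it has enough room whenever $\sigma\ge\sigma_0$, for an absolute constant $\sigma_0$.

Consider a recursive call with modulus $r$. Apart from $s$, the caller keeps the variable from Lemma \ref{lem:merge}(b), and possibly the digit $c<\gamma$ from Reduction B. Let $B$ be the product of their ranges. Since $N'\ge\sqrt N$, Lemma \ref{lem:merge} gives $rB\le N(1+O(N^{-1/6}))$. Use the inverse of Lemma \ref{lem:div} to pack these variables and $s$ into one integer below $SB$. Let $j\ge0$ be least with $SB/2^j\le2r$. Leave the lowest $j$ qubits of the packed integer idle, and pass the rest as the new spill. Its bound $S'=\lceil SB/2^j\rceil$ satisfies
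\begin{equation}
S'\le 2r,\qquad S'\le(1+1/r)\,SB/2^j ,
\end{equation}
because either $j=0$ or $SB/2^j>r$. The recursive call receives the other $\Lambda-j$ qubits, so its slack is
\begin{equation}
\Lambda-j-\log(rS')\ \ge\ \Lambda-\log(rSB)-\log(1+1/r)\ \ge\ \sigma-O(r^{-1/6}).
\end{equation}
When it returns, we unpack. Packing involves only $O(\log N)$-bit integers, so the cost bounds are unaffected.

Along any path in the recursion, the moduli satisfy $N_i\ge N_{i+1}^2$ and $N_i\ge2$. The total loss $\sum_iO(N_i^{-1/6})$ is therefore bounded by an absolute constant. Starting with $\Lambda=n+O(1)$ keeps the slack above $\sigma_0$ in every call.
\end{proof}

\begin{corollary}[Shor's algorithm]\label{cor:shor}
For every $N\le2^n$ and every base $a$ coprime to $N$, the output distribution of Shor's order-finding circuit \cite{Shor} can be sampled exactly on $n+O(1)$ qubits. This takes $n^2\log^3n\,2^{O(\log^*n)}$ NCT gates and $O(n)$ one-qubit gates, measurements and resets.
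\end{corollary}
\begin{proof}
With the semiclassical Fourier transform, the circuit consists of $2n$ multiplications by classical units modulo $N$, all controlled by one recycled qubit \cite{Bea}. Apply Theorem \ref{thm:modN} to each. Adding a control to every gate costs a constant factor and one more ancilla.
\end{proof}

\section{Discussion}\label{sec:disc}

In-place multiplication and inversion modulo $2^n$ need neither ancillas nor more than quasi-linearly many gates. For a classical multiplier, our gate count is within a factor $2^{O(\log^*n)}$ of the $O(n\log n)$ bound of Harvey and van der Hoeven \cite{HH}, which uses workspace freely. We do not claim that it is optimal.

These results are asymptotic. Borrowing memory repeats each subroutine several times, so the constants are large, and we give no finite-size estimates. Section \ref{sec:modN} uses multiplication only through Lemma \ref{lem:mac} and Theorem \ref{thm:main}. Simpler circuits for those two operations could be substituted without losing the $n+O(1)$ qubit count.

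For general $N$ we fall short of the ancilla-free extension asked for in \cite{HSW}. Theorem \ref{thm:modN} needs a constant number of clean ancillas, which we have not optimised, and it covers only classical multipliers. Quantum multipliers and inversion modulo a general $N$ remain open at this cost. It also remains open whether a quantum multiplier modulo $2^n$ admits $O(\M(n))$ gates or polylogarithmic depth without ancillas.

\appendix

\section{Integer multiplication on borrowed memory}\label{app:mac}

We prove Lemma \ref{lem:mac} by strong induction on $n$. A \emph{small multiplication} means a use of the lemma on a shorter register.

\paragraph{Preventing overflow.} Consider $J$ borrowed registers $G_1,\dots,G_J$, called \emph{slots}, of $B$ qubits each. Put $p=\lceil\log J\rceil+1$ and assume $p\le B$. The next lemma spreads one zero bit across all the slots.

\begin{lemma}[Headroom]\label{lem:head}
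There is a circuit $H$ on the slots with $O(J\log J)$ gates, depth $O(\log^2J)$ and $J$ dirty qubits that has the following property. If the top qubit of $G_1$ is initially 0, then every slot ends with a value below $2^B-2^{B-p}$.
\end{lemma}
\begin{proof}
Call a slot \emph{$j$-good} if its top $j$ qubits are not all 1. A $j$-good slot is also $(j+1)$-good. We give a gadget that takes a $j$-good slot and an arbitrary slot, and makes both $(j+1)$-good.

Let their top qubits be $(A,\alpha)$ and $(A',\alpha')$, where $A$ and $A'$ have $j$ qubits each and $A\ne1^j$. First, swap $A$ and $A'$ if $\alpha=0$. Afterwards, $\alpha=1$ implies $A\ne1^j$, and $\alpha=0$ implies $A'\ne1^j$. Second, if $A'=1^j$, exchange the values $00$ and $11$ of $(\alpha,\alpha')$.

If $A'\ne1^j$, the second step does nothing and both slots are $(j+1)$-good. If $A'=1^j$, then $\alpha=1$ and $A\ne1^j$, and the second step leaves $\alpha'=0$. Again both slots are $(j+1)$-good.

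The gadget uses $O(j)$ gates and one dirty qubit. Initially $G_1$ is 1-good. In round $j=1,\dots,p-1$, pair the slots treated so far with untreated ones, as long as any remain, and apply the gadgets in parallel. Since $2^{p-1}\ge J$, all slots end $p$-good.
\end{proof}

\begin{lemma}[Reading the slots]\label{lem:read}
Let $f_1,\dots,f_J$ be functions of some input qubits, with $0\le f_i\le2^{B-p}$. Suppose that a circuit $U$ changes only the slots, and adds each $f_i$ to $G_i$ whenever none of these sums overflows. Suppose that $\mathcal R$ accumulates fixed integer linear combinations of the slot values into some targets. Assume that each target is extended by a dirty lowest qubit, and that $U$ does not touch the extended targets. Then the same combinations of the $f_i$ can be accumulated into the targets with $O(1)$ calls to $U^{\pm1}$, $\mathcal R^{\pm1}$, $H^{\pm1}$ and fan-out.
\end{lemma}
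\begin{proof}
Let $b$ be the top qubit of $G_1$, and let $V$ be the sequence $H,\mathcal R^{-1},U,\mathcal R,U^{-1},H^{-1}$. On every input, $V$ adds some amounts to the extended targets and changes nothing else. If $b=0$, no slot overflows, so these amounts are the desired ones. The sign rule, with control $1-b$, gives a circuit that performs the desired accumulation when $b=0$ and does nothing when $b=1$. Apply this circuit, flip $b$, apply it again, and flip $b$ back.
\end{proof}

\paragraph{Short convolutions.} Let $F\in\Z_{2^W}[\xi]$ be monic of degree $\rho$, and put $\mathcal S=\Z_{2^W}[\xi]/(F)$. An element of $\mathcal S$ is stored in $\rho$ registers of $W$ qubits.

\begin{lemma}\label{lem:conv}
Let $\log(\ell\rho)\le W$ and $m=\ell\rho W$. The product of two elements of $\mathcal S[X]/(X^\ell-1)$, each stored or classical, can be accumulated with $O(1)$ small multiplications on $O(m)$ qubits. The other gates number $O(m\log m)$ and have depth $O(\log^2m)$, and $O(m)$ qubits are borrowed.
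\end{lemma}
\begin{proof}
First consider two univariate polynomials over $\Z_{2^W}$ whose product has $J=O(\ell\rho)$ coefficients. Put $B=2W+2\lceil\log J\rceil+1$. Lift the polynomials to $\Z$ and evaluate them at $2^B$, which gives two words. The coefficients $f_i$ of the lifted product are at most $J2^{2W}\le2^{B-p}$. Let $U$ accumulate the product of the two words into the concatenation of $J$ slots. Let $\mathcal R$ add each slot to its own target. Lemma \ref{lem:read} then accumulates the polynomial product.

The substitution $X=\xi^{4\rho}$ reduces bivariate products to this case. Reduction modulo $X^\ell-1$ consists of additions. For $\deg P<2\rho$ we have
\begin{equation}
P\bmod F=P-F\,\bigl\lfloor P\,\lfloor\xi^{2\rho}/F\rfloor/\xi^{2\rho}\bigr\rfloor ,
\end{equation}
where the floors denote polynomial quotients. So reducing all the coefficients modulo $F$ takes two more products with classical polynomials. These $O(1)$ maps are $\Z_{2^W}$-linear, and the linear rule composes them.
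\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:mac}]
We first build a \emph{wide} circuit. It takes words of $n$ digits and a target of at most $2n+1$ qubits, and it borrows at most $Cn$ qubits for an absolute constant $C$.

\emph{Parameters.} Let $E=2^{\lceil(\log\log n)^2\rceil}$. By \cite[Theorem 3]{APR}, for large $n$ there is an integer $\rho\le(\log n)^{O(\log\log\log n)}$ such that the primes $q$ with $q-1\mid\rho$ have product greater than $2n$. In particular $\rho+1\le E$. Each odd such prime is at most $E$ and divides $2^\rho-1$. Group these odd primes greedily into pairwise coprime products $L_1,L_2,\ldots\in[E,E^2)$, leaving over a product below $E$. Let $d$ be least such that $L=L_1\cdots L_d\ge n/E^4$. Then
\begin{equation}
L<n/E^2,\qquad L\mid 2^\rho-1,\qquad d\log E\le\log n .
\end{equation}
Put $L'=(L+1)/2$, $\rho'=\lceil\rho/2\rceil$, $w=\lceil n/(L'\rho')\rceil$ and $W=5w$. Then $\log n\le w=O(E^4)$ and $L\rho W=O(n)$.

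Choose $F$ irreducible modulo 2, so that $\mathcal S$ is a local ring with residue field $\mathbb F_{2^\rho}$. This field has an element of order $L_k$, and Hensel's lemma lifts it to $\omega_k\in\mathcal S$ with $\omega_k^{L_k}=1$. The elements $L_k$ and $\omega_k^j-1$, for $0<j<L_k$, are units. So the Fourier transform of length $L_k$ over $\mathcal S$ is invertible and turns cyclic convolution into a pointwise product.

\emph{A long convolution.} Since $\Z_L\cong\prod_k\Z_{L_k}$, multiplication in $\mathcal S[X]/(X^L-1)$ is diagonalised by $\Phi=\Phi_d\cdots\Phi_1$. The layer $\Phi_k$ consists of $L/L_k$ disjoint transforms of length $L_k$. With $\eta=\omega_k^{(L_k+1)/2}$, Bluestein's identity reads
\begin{equation}
\omega_k^{ij}=\eta^{i^2}\,\eta^{-(i-j)^2}\,\eta^{j^2}.
\end{equation}
So each of these transforms is a pointwise product, a cyclic convolution and another pointwise product, all with classical operands. The same holds for its inverse. By Lemma \ref{lem:conv} and the linear rule, we can accumulate $\Phi_k^{\pm1}$ in $O(1)$ rounds of parallel small multiplications. Each acts on $O(E^2\rho W)\le E^8$ qubits, and the sizes in one round sum to $O(n)$.

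Give an array $A\in\mathcal S^L$ a borrowed helper array $A'$, and apply the shear rule to each layer in turn. This maps $(A,A')\mapsto(\Phi A,\Psi A')$ for a fixed invertible map $\Psi$. All layers borrow the same $O(n)$ qubits. Transform two operand arrays and a target array in this way, each with its own helper. Accumulate the $L$ pointwise products by Lemma \ref{lem:conv}, and then run the three transforms backwards. The helpers are restored, and the product in $\mathcal S[X]/(X^L-1)$ has been accumulated.

\emph{From convolution to integers.} Cut $x$ into $w$-bit digits $x_{ij}$, with $i<L'$ and $j<\rho'$, so that $x$ is the value of $\sum x_{ij}X^i\xi^j$ at $X=2^{w\rho'}$ and $\xi=2^w$. Do the same for $y$. The product of these two integer polynomials has degree below $L$ in $X$ and below $\rho$ in $\xi$. Its coefficients $P_{ij}$ are at most $n2^{2w}\le2^{3w}$, and
\begin{equation}
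xy=\sum_{i,j}P_{ij}\,2^{w(i\rho'+j)} .
\end{equation}
Lemma \ref{lem:word} accumulates the digits into borrowed operand arrays. Applying the linear rule once for each operand gives a circuit $U$ that adds every $P_{ij}$, modulo $2^W$, to its own slot $G_{ij}$. There are $J=L\rho\le n$ slots, so $p\le2w$ and $P_{ij}\le2^{W-p}$.

Let $\mathcal R$ accumulate $\sum G_{ij}2^{w(i\rho'+j)}$. Group the terms by $i\bmod2$ and $(i\rho'+j)\bmod5$. Since $j<2\rho'$ and $W=5w$, the terms in one group do not overlap. So $\mathcal R$ consists of ten additions of words. Lemma \ref{lem:read} now accumulates $xy$, which completes the wide circuit.

\emph{Borrowing from the target.} Now let the target have $n$ qubits. Reduce $x$ and $y$ modulo $2^n$, and cut them into $O(1)$ pieces of $h=\lfloor n/(C+3)\rfloor$ digits. The product of two pieces is below $2^{2h}$. Add it to the appropriate window of $2h+1$ target qubits, truncating the window if it passes the top. The wide circuit for size $h$ does this by borrowing $Ch$ target qubits outside the window. Lemma \ref{lem:carry} propagates the carry, and it needs the only external dirty qubit.

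\emph{Cost.} Let $\psi(n)$ be the largest value of (gate count)$/(m\log m)$ over target sizes $2\le m\le n$. We use $O(d)$ rounds of small multiplications. Each round costs $O(n\log E\,(1+\psi(E^8)))$ gates, including the other gates of Lemma \ref{lem:conv}. Everything else costs $O(n\log n)$. Since $d\log E\le\log n$, and $E$ is non-decreasing in $n$, we get
\begin{equation}
\psi(n)=O\bigl(1+\psi(E^8)\bigr).
\end{equation}
For large $n$, two applications of the map $n\mapsto E^8$ give a number below $\log n$. Hence $\psi(n)=O(\kappa^{\log^*n})$ for an absolute constant $\kappa$.

For the depth, suppose inductively that small multiplications on $m$ qubits have depth at most $c\log^2m$, with $c\ge1$. The depth for size $n$ is then
\begin{equation}
O(cd\log^2E)+O(\log^2n)=O(c\log n\log E)+O(\log^2n).
\end{equation}
Since $\log E=o(\log n)$, this is at most $c\log^2n$ for all $n$ above an absolute threshold, provided that $c$ is a large enough constant. Enlarging $c$ covers the smaller $n$.
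\end{proof}

\section{In-place division}\label{app:div}

\begin{proof}[Proof of Lemma \ref{lem:div}]
Put $k=\lceil\log r\rceil$ and $j=\lceil\log(B/r)\rceil$. We solve the following problem of \emph{type} $(j,k)$. The input $w<2^jr$ occupies $j+k$ qubits. It is to be replaced by its quotient on the top $j$ qubits and its remainder on the other $k$. We use two reductions.

\emph{Splitting the quotient.} Let $j=j_1+j_2$. Divide $\lfloor w/2^{j_2}\rfloor<2^{j_1}r$ by $r$. The remainder, followed by the lowest $j_2$ qubits of $w$, is below $2^{j_2}r$. Divide it by $r$. These are problems of types $(j_1,k)$ and $(j_2,k)$, and no further gates are needed.

\emph{Truncating the divisor.} Suppose that $i=k-j-2>0$. Put $r_1=\lceil r/2^i\rceil$, $r^+=2^ir_1$ and $\delta=r^+-r<2^i$. Dividing $\lfloor w/2^i\rfloor<2^jr_1$ by $r_1$ is a problem of type $(j,j+2)$. Together with the lowest $i$ qubits, it leaves $(q',\rho')$ with $w=q'r^++\rho'$ and $0\le\rho'<r^+$. Add $q'\delta$ to $\rho'$ by Lemma \ref{lem:mac}, using $O(1)$ temporary high qubits. The result is
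\begin{equation}
0\le w-q'r<r+2^j\delta<r+2^{k-2}<2r .
\end{equation}
Compute the flag $[w-q'r\ge r]$. If it is set, subtract $r$ and increment $q'$. This gives the true quotient $q$ and remainder $\rho$. The flag is set exactly when $q>\lfloor w/r^+\rfloor$, that is, when $\rho-q\delta=w-qr^+<0$. To erase it, subtract $q\delta$ from $\rho$, XOR the sign bit into the flag, and add $q\delta$ back. The overhead is $O(\M(j+k))$ gates and depth $O(\log^2(j+k))$.

After one truncation we may assume $k\le j+2$. If $j\le1$, the problem has bounded size. Otherwise, split $j$ into halves and truncate in each half if needed. The costs obey $G(j)=2G(j/2)+O(\M(j))$ and $D(j)=2D(j/2)+O(\log^2j)$, which give the stated bounds. Each step uses its $O(1)$ ancillas only after its recursive call has returned, so all steps share them.
\end{proof}

\end{document}
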